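\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\V{\mathcal{V}}
\def\U{\mathcal{U}}
\def\g{\mathfrak{g}}
\def\t{\mathfrak{t}}
\def\tg{\widetilde{\mathfrak{g}}}
\def\tN{\widetilde{\mathcal{N}}}
\def\T{\mathsf{T}}
\def\J{\mathsf{J}}
\def\sR{\mathsf{R}}
\def\sM{\mathsf{M}}
\def\sN{\mathsf{N}}
\def\Db{\mathrm{D}^b}
\def\Dle{\mathrm{D}^{\le 0}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\gr}{gr}
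\DeclareMathOperator{\MHM}{MHM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Pic}{Pic}

\title{Hodge modules and the noncommutative Springer resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Hodge filtration turns a twisted mixed Hodge module on a flag variety into a coherent sheaf on the Springer resolution. The derived category of the Springer resolution carries exotic t-structures, indexed by alcoves, which originate in modular representation theory. We show that the associated graded of every Hodge module lies in the heart determined by its twist, and that each of these t-structures can be recovered from Hodge modules.

The proof rests on a vanishing theorem for Ext groups between the associated gradeds of two Hodge modules. As applications, we find the exact range of twists in which the Hodge filtration has no higher cohomology, and we show that an irreducible Hodge module gives a module without embedded components over the noncommutative Springer resolution.
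\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Hodge modules and exotic sheaves}
Let $X=G/B$ be the flag variety of a complex semisimple group, let $d=\dim X$, and let $\tN=T^*X$. For each real weight $\ell$ there is a category $\sM(\ell)$ of twisted mixed Hodge modules on $X$, normalized so that the untwisted modules have $\ell=\rho$. An object $M\in\sM(\ell)$ gives a coherent sheaf $\gr M$ on $\tN$.

Bezrukavnikov and Mirkovi\'c \cite{Be,BM} attached to every alcove $A$ a t-structure on $\Db(\tN)$. It is given by a tilting bundle $\E_A$, whose endomorphism algebra is the noncommutative Springer resolution. Their construction passes through characteristic $p$, where these t-structures describe representations of the Lie algebra.

Both theories are governed by braid groups, so it is natural to ask whether $\gr M$ is an exotic sheaf. In other words, is $\gr M$ a module over the noncommutative Springer resolution, rather than a complex of modules? As far as we know, the expectation that it should be is due to Bezrukavnikov. We know of no precise formulation in print, although related conjectures about $\gr$ appear in \cite[Section 6]{BV}.

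Our main result (Theorem \ref{thm:main}) answers this question for all Hodge modules and all real twists. Let $A(\ell)$ be the alcove which contains $\ell-\epsilon\rho$ for small $\epsilon>0$. We prove that
\begin{equation}\label{eq:intro}
\Ext^i(\E_{A(\ell)},\gr M)=0\qquad\text{for all $i>0$ and all $M\in\sM(\ell)$.}
\end{equation}
The module $M$ need not be equivariant or of geometric origin.

\subsection{Recovering the t-structures}
We also prove a converse. If $\ell\in A$, then the nonpositive part of the t-structure attached to $A$ is
$$\{\F\in\Db(\tN):\Ext^i(\gr M,\F)=0\text{ for all $i>d$ and all $M\in\sM(\ell)$}\}.$$
The summands of $\E_A$ have a similar characterization (Corollary \ref{cor:summands}). So the noncommutative Springer resolution is determined, up to Morita equivalence, by Hodge theory on $X$.

In the proof we take this formula as a definition. We show that the resulting subcategory depends only on the alcove and is generated by a tilting bundle, and only then compare it with \cite{BM}. The vanishing \eqref{eq:intro} comes from a Kodaira-type theorem for pairs (Theorem \ref{thm:pairs}): if the twist of $N$ minus the twist of $M$ is ample, then $\Ext^i(\gr M,\gr N)=0$ for $i>d$.

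\subsection{Earlier work}
The closest result is due to Davis and Vilonen \cite[Theorem 1.3]{DV}. Answering a question of Tanisaki, they proved that $\gr M$ has no higher cohomology when $\ell$ is dominant. In the fundamental alcove this is \eqref{eq:intro} for the single summand $\O$ of the tilting bundle. We do not use that theorem, but we rely on their twisted Kodaira vanishing theorem and their theory of deformations of Hodge modules.

The relation between $\gr$ and the Hecke algebra was established on Grothendieck groups by Tanisaki \cite{T}. The braid group action on $\Db(\tN)$ is due to Bezrukavnikov and Riche \cite{R,BR}, and intertwining functors for Hodge modules were studied by Davis and Mason-Brown \cite{DM}. Su, Zhao and Zhong \cite{SZZ} related K-theoretic stable bases, which also depend on an alcove, to modular representations. The idea of building the tilting bundle from $\O$ by reflection functors is taken from \cite[Section 2]{BM}.

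\subsection{Applications}
We give two applications in section \ref{sec:app}. First, the Hodge filtration of every $M\in\sM(\ell)$ has no higher cohomology if and only if $\la\ell,\beta^\vee\ra>-1$ for all positive roots $\beta$ (Theorem \ref{thm:range}). This is the optimal form of the theorem of Davis and Vilonen. It parallels Broer's criterion for line bundles on $\tN$ \cite{Br}.

Second, let $\ell$ be strictly dominant and $V=\Gamma(X,M)$. The $\O(\g)$-module $\gr V$ can have embedded components even if $V$ is irreducible. We show that this does not happen for $\Hom(\E_{A(\ell)},\gr M)$, and that this module is Cohen--Macaulay exactly when $V$ is (Theorem \ref{thm:duality} and Corollary \ref{cor:pure}).

\subsection{Generalizations}
In section \ref{sec:parabolic} we extend \eqref{eq:intro} to all partial flag varieties, using the compatibility of $\gr$ with convolution proved by Cautis, Dodd and Kamnitzer \cite{CDK}. In that setting we leave the converse as a conjecture.

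\section{Twisted mixed Hodge modules}\label{sec:mhm}

\subsection{Notation}
We work over $\C$. We write $\Db(Y)$ for the bounded derived category of coherent sheaves on $Y$, and $\Dle$ for the complexes with no cohomology sheaves in positive degrees. Pull-backs, push-forwards and tensor products are derived, and $\F^\vee=R\mathcal{H}om(\F,\O)$. Line bundles on $Y$ are pulled back to $T^*Y$ without change of notation.

We use complex mixed Hodge modules \cite{Sa1,Sa2,SS}, regarded as left $\D$-modules, and their twisted version from \cite[Section 2]{DV}. If $Y$ is smooth and $\lambda$ is a real linear combination of line bundles on $Y$, there is an abelian category $\MHM_\lambda(Y)$. After trivializing the line bundles, its objects become ordinary mixed Hodge modules. A change of trivialization tensors them with a unitary connection of rank one, which does not affect the associated graded. So the Hodge filtration gives an exact faithful functor
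$$\gr:\MHM_\lambda(Y)\to\mathrm{Coh}(T^*Y).$$
Tensoring with a line bundle $L$ commutes with $\gr$ and adds $L$ to the twist. We ignore Tate twists and the grading on $\gr M$. The existence of this grading does imply that $\gr M$ is isomorphic to its pull-back under multiplication by $-1$ on the fibres.

\subsection{Operations}
For a morphism $f:Y\to Z$ of smooth varieties, consider
$$T^*Y\xleftarrow{\ \varpi\ }Y\times_ZT^*Z\xrightarrow{\ p\ }T^*Z$$
and put $f^+\F=\varpi_*p^*\F$ and $f_+\F=p_*(\varpi^*\F\otimes\omega_{Y/Z})$. By Laumon \cite{L} (see also \cite[Section 3]{CDK}), $\gr$ takes smooth pull-back of filtered $\D$-modules to $f^+$ and proper push-forward to $f_+$. We need the following facts. The first three are due to Saito. They apply to twisted modules because they are local on $Y$ or $Z$.

\begin{enumerate}
\item[(H1)] External products and smooth pull-backs of Hodge modules, with the obvious filtrations, are Hodge modules.
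\item[(H2)] Duality $\mathbb{D}$ exchanges $\MHM_\lambda(Y)$ and $\MHM_{-\lambda}(Y)$, and
$$(\gr M)^\vee\cong\gr(\mathbb{D}M)\otimes\omega_Y[-\dim Y].$$
\item[(H3)] If $f$ is projective and the twist of $M$ is pulled back from $Z$, then the filtered push-forward is strict, so that $\mathcal{H}^k(f_+\gr M)\cong\gr H^k(f_*M)$.
\item[(H4)] If $f$ is projective and the twist of $M$ is a positive combination of $f$-ample line bundles, then $f_+\gr M\in\Dle$. This is the relative form of \cite[Theorem 1.2]{DV}, proved in \cite[Section 4]{DV}.
\end{enumerate}

\subsection{Extensions across a divisor}\label{se:K}
Let $D\subset Y$ be a smooth divisor, with local coordinates $t,y_1,\dots,y_n$ in which $D=\{t=0\}$. For $0\le a\le1$, the modules
$$\D_Y/\D_Y(t\partial_t+a,\partial_{y_1},\dots,\partial_{y_n})$$
with their order filtrations glue to a Hodge module $K_a\in\MHM_{-aD}(Y)$. It extends the unitary local system $t^{-a}$ on $Y\setminus D$. It is the $!$-extension if $a<1$ and the $*$-extension if $a>0$, by the description of these extensions in \cite[Section 3]{Sa2}. Taking symbols gives
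\begin{equation}\label{eq:K}
\gr K_a\cong\O_\Sigma,
\end{equation}
where $\Sigma\subset T^*Y$ is the reduced union of the zero section and the conormal bundle of $D$.

\subsection{Changing the twist}
Let $f$ be a section of a line bundle $L$ and let $j:U\to Y$ be the locus where $f\neq0$. Each $M\in\MHM_\lambda(U)$ belongs to a family $f^uM\in\MHM_{\lambda+uL}(U)$, $u\in\R$. The map $j_!f^uM\to j_*f^uM$ is an isomorphism for all but finitely many $u$ modulo $\Z$. By \cite[Theorem 1.1 and Section 3]{DV}, for every $u$ and all small $\epsilon>0$ we have
\begin{equation}\label{eq:semi}
\gr j_!f^{u-\epsilon}M\cong\gr j_!f^uM,\qquad\gr j_*f^{u+\epsilon}M\cong\gr j_*f^uM.
\end{equation}
The next lemma isolates the induction which Davis and Vilonen use to prove (H4).

\begin{Lemma}\label{lem:deform}
Let $Y$ be projective, let $\nu$ be a positive combination of very ample line bundles, and let $M\in\MHM_\lambda(Y)$. Then $\gr M$ is an iterated extension of objects $(\gr N)[-k]$ with $N\in\MHM_{\lambda+\nu}(Y)$ and $k\ge0$.
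\end{Lemma}

\begin{proof}
We may assume that $\nu=sL$ with $L$ very ample and $s>0$. Let $\mathcal{C}$ be the class of iterated extensions in the statement. We prove by induction on $n=\dim\supp M$ that $\gr M\in\mathcal{C}$ whenever $M\in\MHM_{\lambda+tL}(Y)$ with $t\le s$.

Suppose that $M'\to M''$ is a morphism in one of these categories whose kernel $M_1$ and cokernel $M_2$ have support of dimension less than $n$. Then $\gr M'$ is an iterated extension of $\gr M_1$, $(\gr M_2)[-1]$ and $\gr M''$. By induction,
\begin{equation}\label{eq:step}
\gr M''\in\mathcal{C}\ \Longrightarrow\ \gr M'\in\mathcal{C}.
\end{equation}

Choose a section $f$ of $L$ which does not vanish identically on any component of $\supp M$, and put $N_u=f^{u-t}j^*M$. Choose $t=t_0<\dots<t_m=s$ such that $j_!N_u=j_*N_u$ on each open interval $(t_i,t_{i+1})$. By \eqref{eq:semi}, the sheaf $\gr j_*N_u$ is constant on such an interval, and
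$$\gr j_*N_{t_i}\cong\gr j_!N_{t_{i+1}}.$$
Now $\gr j_*N_{t_m}\in\mathcal{C}$ by definition. Applying \eqref{eq:step} to $j_!N_{t_i}\to j_*N_{t_i}$ for $i=m,\dots,1$ gives $\gr j_*N_{t_0}\in\mathcal{C}$. One more application, to $M\to j_*j^*M$, finishes the proof.
\end{proof}

\section{Vanishing for pairs of Hodge modules}

From now on $G$ is simply connected and semisimple. The following is the main result in this section.

\begin{Theorem}\label{thm:pairs}
Let $X=G/P$ be a partial flag variety of dimension $d$, and let $M\in\MHM_\lambda(X)$ and $N\in\MHM_\mu(X)$.
\begin{enumerate}
\item If $\lambda+\mu$ is ample, then $H^i(T^*X,\gr M\otimes\gr N\otimes\omega_X)=0$ for $i>0$.
\item If $\mu-\lambda$ is ample, then $\Ext^i(\gr M,\gr N)=0$ for $i>d$.
\end{enumerate}
\end{Theorem}

For $M=\O_X$, part (1) is the twisted Kodaira--Saito theorem. One cannot reduce to this case by forming $M\otimes N$, because $\gr$ does not commute with tensor products of Hodge modules. Instead, as in Kleiman's transversality theorem, we move $M$ using the group.

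\begin{proof}
The map $m:G\times X\to X\times X$, $(g,x)\mapsto(gx,x)$, is smooth. So $Q=m^*(M\boxtimes N)$ is a Hodge module. Every line bundle on $X$ is $G$-equivariant, so the twist of $Q$ is the pull-back of $\lambda+\mu$ from the second factor. If $q:G\times X\to G$ is the projection, (H4) gives $q_+\gr Q\in\Dle$.

The sheaf $\gr Q$ is the pull-back of $\gr M\boxtimes\gr N$ to the subbundle
$$\{(g,x,\xi,\eta):\xi\in T^*_{gx}X,\ \eta\in T^*_xX\}\subset T^*(G\times X).$$
The component of such a covector along $X$ is $g^{-1}\xi+\eta$. Hence this subbundle meets $q^*T^*G$ transversally, in a copy of $G\times T^*X$. It follows that the push-forward of $q_+\gr Q$ along the affine map $T^*G\to G$ is
$$\mathrm{pr}_{G*}\bigl(\varphi^*(\gr M\boxtimes\gr N)\otimes\omega_X\bigr),\qquad\varphi(g,\eta)=(-g\eta,\eta),$$
where $\mathrm{pr}_G:G\times T^*X\to G$. This quasi-coherent complex lies in degrees $\le0$, and so does its derived fibre at $1\in G$. Since $\mathrm{pr}_G$ is flat, base change identifies that fibre with $R\Gamma(T^*X,\gr M\otimes\gr N\otimes\omega_X)$. This proves (1).

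By (H2) we have
$$\RHom(\gr M,\gr N)\cong R\Gamma(\gr\mathbb{D}M\otimes\gr N\otimes\omega_X)[-d],$$
so (2) follows from (1).
\end{proof}

\section{The braid group action and intertwining functors}

\subsection{Notation}
Let $X=G/B$, $d=\dim X$, and let $r$ be the rank of $G$. We denote the weight lattice by $\Lambda$, the Weyl group by $W$ and its longest element by $w_0$. The line bundle $\O(\mu)$ is ample when $\mu$ is strictly dominant, and $\theta_\mu$ denotes the functor of tensoring with it.

For $\ell\in\Lambda_\R$ we put $\sM(\ell)=\MHM_{\ell-\rho}(X)$. The functor $M\mapsto M^\dagger=\mathbb{D}M\otimes\omega_X$ exchanges $\sM(\ell)$ and $\sM(-\ell)$, and (H2) becomes
\begin{equation}\label{eq:dagger}
(\gr M)^\vee\cong\gr M^\dagger[-d].
\end{equation}

Alcoves are the components of the complement of the hyperplanes $\la\cdot,\beta^\vee\ra=n$, where $\beta$ is a positive root and $n\in\Z$. The fundamental alcove $A_0$ is given by $0<\la\cdot,\beta^\vee\ra<1$ for all $\beta>0$. Of two alcoves which share a facet, the \emph{upper} one is the one on which the corresponding function $\la\cdot,\beta^\vee\ra$ is larger. For a simple root $\alpha$, we write $H_\alpha$ for the hyperplane $\la\cdot,\alpha^\vee\ra=0$.

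\subsection{The kernels}\label{se:kernels}
Let $\pi:\tg\to\g$ be the Grothendieck--Springer map and $i:\tN\to\tg$ the inclusion. Fix a simple root $\alpha$. Let $X_\alpha=G/P_\alpha$ and $Y_\alpha=X\times_{X_\alpha}X$, with projections $p_1,p_2$ and diagonal divisor $D$. Writing $\O(\mu,\nu)=p_1^*\O(\mu)\otimes p_2^*\O(\nu)$, we have
$$\O(-D)\cong\O(\rho-\alpha,-\rho)\cong\O(-\rho,\rho-\alpha).$$
Consequently, in $\Pic(Y_\alpha)_\R$,
\begin{equation}\label{eq:pic}
p_1^*\ell-\la\ell,\alpha^\vee\ra D=p_2^*(s_\alpha\ell).
\end{equation}

Let $\pi_\alpha:\tg\to\tg_\alpha=G\times^{P_\alpha}\mathfrak{p}_\alpha$ be the natural map. The scheme $\tg\times_{\tg_\alpha}\tg$ is the reduced union of the diagonal and one other component $\widetilde Z_\alpha$. The restriction of $\widetilde Z_\alpha$ to $\tN$ is the reduced scheme
$$Z_\alpha=\Delta\cup C_\alpha\subset\tN\times\tN,\qquad C_\alpha=T^*X_\alpha\times_{X_\alpha}Y_\alpha.$$
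We write $\T_\alpha$ for the functors with kernels $\O_{\widetilde Z_\alpha}$ and $\O_{Z_\alpha}$, and $\sR_\alpha=\pi_\alpha^*\pi_{\alpha*}$ for the reflection functor on $\Db(\tg)$. We recall the following from \cite{R,BR} and \cite[Sections 2.1, 2.3]{BM}.

\begin{enumerate}
\item[(B1)] $\T_\alpha$ is an equivalence. The kernel of its inverse is obtained by twisting its kernel by $\O(-D)$.
\item[(B2)] $\T_\alpha$ commutes with $i_*$ and $i^*$, and $\T_\alpha\O\cong\O$.
\item[(B3)] For $\V\in\Db(\tg)$ there are exact triangles
$$\V\to\sR_\alpha\V\to\T_\alpha\V\qquad\text{and}\qquad\T_\alpha^{-1}\V\to\sR_\alpha\V\to\V.$$
\end{enumerate}

By (B1) we have $\T_\alpha\theta_{s_\alpha\rho}\T_\alpha\cong\theta_\rho$. Also, $\T_\alpha$ commutes with $\theta_\mu$ if $\la\mu,\alpha^\vee\ra=0$. Since the kernel is symmetric, $R\Gamma(\T_\alpha\V\otimes\F)\cong R\Gamma(\V\otimes\T_\alpha\F)$, which means that $(\T_\alpha\V)^\vee\cong\T_\alpha^{-1}(\V^\vee)$. For $k\in\Z$ we define
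$$\J_{\alpha,k}=\theta_{ks_\alpha\rho}\,\T_\alpha^{-1}\,\theta_{-k\rho}.$$
The relations above give
\begin{equation}\label{eq:J}
\J_{\alpha,k}^{-1}\cong\J_{\alpha,-k-1},\qquad(\J_{\alpha,k}\V)^\vee\cong\J_{\alpha,-k-1}(\V^\vee).
\end{equation}
In particular $\J_{\alpha,0}=\T_\alpha^{-1}$ and $\J_{\alpha,-1}\cong\T_\alpha$.

\subsection{The associated graded of an intertwining functor}
Suppose that $a=\la\ell,\alpha^\vee\ra$ lies in $[0,1]$, and let $K_a$ be the module of section \ref{se:K} for $D\subset Y_\alpha$. For a filtered $\D$-module $M$ with twist $\ell-\rho$, or a bounded complex of such, put
$$Q=p_1^*M\otimes K_a\otimes\O(\rho,-\rho),\qquad I_\alpha M=p_{2*}Q,$$
where $p_{2*}$ is the filtered push-forward. This makes sense because the twist of $Q$ is $p_2^*(s_\alpha\ell-\rho)$, by \eqref{eq:pic}. These are filtered versions of the intertwining functors of \cite{BB} (compare \cite[Section 3]{DM}).

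\begin{Proposition}\label{prop:I}
We have $\gr I_\alpha M\cong\T_\alpha^{-1}\gr M$. If $M\in\sM(\ell)$ and $0<a<1$, then $I_\alpha M\in\sM(s_\alpha\ell)$.
\end{Proposition}

\begin{proof}
The pair $(Y_\alpha,D)$ is a locally trivial bundle over $X$ via $p_1$. So $p_1^*M\otimes K_a$ is locally an external product. By \eqref{eq:K}, its associated graded is obtained by pulling $\gr M$ back to $\Sigma'=T^*X\times_X\Sigma$ and pushing forward along
$$\Sigma'\to T^*Y_\alpha,\qquad(\xi,\kappa)\mapsto p_1^*\xi+\kappa.$$
To apply $p_{2+}$ we restrict to the hypersurface $p_2^*T^*X\subset T^*Y_\alpha$. Its preimage in $\Sigma'$ is
$$\{(y,\xi,\eta)\in T^*(X\times X)|_{Y_\alpha}:p_2^*\eta-p_1^*\xi\in\Sigma\}.$$
This is the preimage of $\Sigma$ under a surjection of vector bundles, so it is reduced. The zero section contributes $C_\alpha$ and the conormal bundle contributes $\Delta$. So the preimage is $Z_\alpha$.

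The scheme $\Sigma'$ is reduced of pure dimension $2d+1$, while $\dim Z_\alpha=2d$. Hence a local equation of the hypersurface is a nonzerodivisor on $\Sigma'$, and base change applies. The relative canonical bundle of $p_2$ is $\O(-\alpha,0)$. We conclude that $\gr I_\alpha M$ is the transform of $\gr M$ with kernel $\O_{Z_\alpha}(\rho-\alpha,-\rho)=\O_{Z_\alpha}(-D)$. By (B1) this is $\T_\alpha^{-1}\gr M$.

If $M$ is a Hodge module and $0<a<1$, the local product description shows that $Q$ is both the $!$-extension and the $*$-extension of its restriction to $Y_\alpha\setminus D$. This open set is affine over $X$ via $p_2$. By Artin vanishing $p_{2*}Q$ is concentrated in degree zero, and by (H3) it is a Hodge module.
\end{proof}

\begin{Corollary}\label{cor:J}
If $k<\la\ell,\alpha^\vee\ra<k+1$, then $\J_{\alpha,k}$ maps the class of sheaves $\gr M$ with $M\in\sM(\ell)$ onto the class of sheaves $\gr N$ with $N\in\sM(s_\alpha\ell)$.
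\end{Corollary}

\begin{proof}
Proposition \ref{prop:I}, applied to $\ell-k\rho$, shows that it maps the first class into the second. The same holds for its inverse $\J_{\alpha,-k-1}$ with the two classes exchanged.
\end{proof}

\subsection{A splitting lemma}
The following is a geometric form of a familiar property of Soergel bimodules.

\begin{Lemma}\label{lem:split}
Let $w_0=s_{\alpha_1}\cdots s_{\alpha_d}$ be a reduced expression. For every $\F\in\Db(\tg)$, the object $\pi^*\pi_*\F$ is a direct summand of $\F'=\sR_{\alpha_1}\cdots\sR_{\alpha_d}\F$.
\end{Lemma}

\begin{proof}
Let $\t$ be the Cartan subalgebra and $R=\O(\t)$. Factor $\pi$ as
$$\tg\xrightarrow{\ \sigma\ }S=\g\times_{\t/W}\t\xrightarrow{\ f\ }\g.$$
Recall that $S$ is Gorenstein, $\sigma_*\O\cong\O$ and $\sigma^!\O\cong\O$. So on perfect complexes $\sigma^*$ is fully faithful, $\sigma^!\cong\sigma^*$, and the maps $\mathrm{id}\to\sigma_*\sigma^*$ and $\sigma_*\sigma^!\to\mathrm{id}$ are isomorphisms.

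The map $\tg\to\tg_\alpha\times_{\t/s_\alpha}\t$ also pushes $\O$ forward to $\O$. The projection formula and flat base change then give $\sigma_*\sR_\alpha\F\cong R\otimes_{R^{s_\alpha}}\sigma_*\F$. Thus $\sigma_*\F'$ is obtained from $\sigma_*\F$ by tensoring with the Bott--Samelson bimodule of our reduced expression. That bimodule has $R\otimes_{R^W}R$ as a direct summand \cite{So}. So the perfect complex $\mathcal{G}=f^*\pi_*\F$ is a direct summand of $\sigma_*\F'$.

The inclusion and the projection are adjoint to maps $\sigma^*\mathcal{G}\to\F'\to\sigma^!\mathcal{G}$, whose composition becomes an isomorphism after applying $\sigma_*$. After identifying $\sigma^!\mathcal{G}$ with $\sigma^*\mathcal{G}$, this composition is $\sigma^*$ of an endomorphism of $\mathcal{G}$. It is therefore an isomorphism. Since $\sigma^*\mathcal{G}=\pi^*\pi_*\F$, we are done.
\end{proof}

\section{The exotic t-structures}\label{sec:main}

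A \emph{tilting bundle} on $\tN$ is a vector bundle $\E$ with $\Ext^{>0}(\E,\E)=0$ which generates $\Db(\tN)$ as a thick subcategory. The functor $\RHom(\E,-)$ then identifies $\Db(\tN)$ with the bounded derived category of finitely generated $\End(\E)$-modules, all of whose objects are perfect. In this way $\E$ defines a t-structure.

The Coxeter generators of the affine braid group act by the functors $\T_\alpha$, together with one functor $\T_0=\theta_\gamma\T_{s_\gamma}^{-1}$ for each simple factor of $G$. Here $\gamma^\vee$ is the highest coroot of that factor, and $\T_{s_\gamma}$ is the product of the $\T_\alpha$ along a reduced expression for $s_\gamma$. By \cite[Section 1.5]{BM}, there is a unique t-structure on $\Db(\tN)$ for which $R\Gamma$ is exact and all these generators are right exact. This is the \emph{exotic} t-structure. The t-structures attached to other alcoves are its translates under the braid group \cite[Section 1.8]{BM}. We index them as in part (2) below.

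For $\ell\in\Lambda_\R$ define
$$\U(\ell)=\{\F\in\Db(\tN):\Ext^{>d}(\gr M,\F)=0\text{ for all }M\in\sM(\ell)\}.$$
This class is closed under extensions, direct summands and $[1]$. Recall that $A(\ell)$ is the alcove containing $\ell-\epsilon\rho$ for small $\epsilon>0$.

\begin{Theorem}\label{thm:main}
The class $\U(\ell)$ is the same for all $\ell$ in an alcove $A$. Denote it by $\U_A$.
\begin{enumerate}
\item There is a tilting bundle $\E_A$ such that
$$\U_A=\{\F:\Ext^{>0}(\E_A,\F)=0\},\qquad\U_{-A}=\{\F:\Ext^{>0}(\E_A^\vee,\F)=0\}.$$
\item The t-structure with nonpositive part $\U_{A_0}$ is the exotic t-structure. We have $\theta_\mu\U_A=\U_{A+\mu}$ for $\mu\in\Lambda$, and $\J_{\alpha,k}\U_A=\U_{s_\alpha A}$ if $k<\la\cdot,\alpha^\vee\ra<k+1$ on $A$.
\item For every $\ell\in\Lambda_\R$ and $M\in\sM(\ell)$ we have $\Ext^{>0}(\E_{A(\ell)},\gr M)=0$. Thus $\gr M$ lies in the heart attached to $A(\ell)$, and
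$$\sN(M)=\Hom(\E_{A(\ell)},\gr M)$$
is an exact faithful functor from $\sM(\ell)$ to $\End(\E_{A(\ell)})$-modules.
\end{enumerate}
\end{Theorem}

\subsection{Dependence on the twist}

\begin{Proposition}\label{prop:U}
The class $\U(\ell)$ is constant on each alcove $A$, and the last two formulas of Theorem \ref{thm:main}(2) hold. Moreover:
\begin{enumerate}
\item if $A$ and $A'$ share a facet and $A'$ is the upper one, then $\U_{A'}\subset\U_A$;
\item if $A$ has a facet in $H_\alpha$, then $\T_\alpha\U_A\subset\U_A$;
\item $\U_A\subset\Dle$;
\item $\gr M\in\U_{A(\ell)}$ for all $\ell\in\Lambda_\R$ and $M\in\sM(\ell)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Lemma \ref{lem:deform} shows that
\begin{equation}\label{eq:mono}
\U(\ell')\subset\U(\ell)\qquad\text{if $\ell'-\ell$ is strictly dominant.}
\end{equation}
By Corollary \ref{cor:J}, we have $\J_{\alpha,k}\U(\ell)=\U(s_\alpha\ell)$ when $k<\la\ell,\alpha^\vee\ra<k+1$. Composing such functors gives an equivalence, depending only on $A$, which takes $\U(\ell)$ to $\U(w_0\ell)$ for every $\ell\in A$.

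Now let $\ell,\ell'\in A$ with $\ell'-\ell$ strictly dominant. Then $w_0\ell-w_0\ell'$ is also strictly dominant, so $\U(w_0\ell)\subset\U(w_0\ell')$. Hence $\U(\ell)\subset\U(\ell')$, and \eqref{eq:mono} is an equality. For a given $\ell\in A$, one choice of $\ell'$ works for all points near $\ell$. So $\U(\ell)$ is locally constant on $A$, and therefore constant. The formula for $\J_{\alpha,k}\U_A$ follows, and the one for $\theta_\mu\U_A$ is clear.

Part (1) is \eqref{eq:mono} for the points $\ell\pm\epsilon\rho$, where $\ell$ is a general point of the common facet.

For (2), let $A^+$ and $A^-$ be the upper and lower alcoves along the given facet. Then $\T_\alpha\U_{A^-}=\J_{\alpha,-1}\U_{A^-}=\U_{A^+}$, and $\U_{A^+}\subset\U_{A^-}$. So $\T_\alpha$ preserves both classes.

For (3), note that $\sM(\ell)$ contains a module supported at any given point $x$, with associated graded $\O_{T_x^*X}$. We have
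$$\RHom(\O_{T_x^*X},\F)\cong R\Gamma(\F|_{T_x^*X})[-d],$$
where the restriction is derived. If $\F\in\U_A$, then $\F|_{T^*_xX}\in\Dle$ for all $x$, because $T_x^*X$ is affine. Nakayama's lemma gives $\F\in\Dle$.

Finally, Theorem \ref{thm:pairs}(2) says that $\gr M\in\U(\ell-\epsilon\rho)$, which is (4).
\end{proof}

\begin{Proposition}\label{prop:gamma}
If $A=A_0$ or $A=-A_0$, then $H^{>0}(\tN,\F)=0$ for all $\F\in\U_A$.
\end{Proposition}

\begin{proof}
Let $\widetilde\U\subset\Db(\tg)$ be the closure of $i_*\U_A$ under extensions. It is contained in $\Dle$ by Proposition \ref{prop:U}(3). By (B2) and (B3), $\sR_\alpha i_*\F$ is an extension of $i_*\T_\alpha\F$ by $i_*\F$. The alcove $A$ has a facet in every $H_\alpha$, so Proposition \ref{prop:U}(2) shows that every $\sR_\alpha$ preserves $\widetilde\U$.

Lemma \ref{lem:split} now gives $\pi^*\pi_*i_*\F\in\Dle$. Since $\pi$ is surjective, Nakayama's lemma implies $\pi_*i_*\F\in\Dle$. This is the claim, because $\g$ is affine.
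\end{proof}

\subsection{Adapted bundles}

\begin{Definition}
An object $\V\in\Db(\tN)$ is \textbf{adapted} to $A$ if
$$\Ext^{>0}(\V,\F)=0\ \text{ for all }\F\in\U_A,\qquad\Ext^{>0}(\V^\vee,\F)=0\ \text{ for all }\F\in\U_{-A}.$$
\end{Definition}

Proposition \ref{prop:gamma} says that $\O$ is adapted to $A_0$. By \eqref{eq:dagger} we have $\RHom(\gr M^\dagger,\V^\vee)\cong\RHom(\V,\gr M)[-d]$. So for $\ell\in A$,
\begin{equation}\label{eq:dual}
\V^\vee\in\U_{-A}\iff\Ext^{>0}(\V,\gr M)=0\ \text{ for all }M\in\sM(\ell).
\end{equation}

\begin{Lemma}\label{lem:adapted}
If $\V$ is adapted to $A$, then $\V\in\U_A$ and $\V^\vee\in\U_{-A}$. Moreover, $\V$ is a vector bundle and $\Ext^{>0}(\V,\V)=0$.
\end{Lemma}

\begin{proof}
Proposition \ref{prop:U}(4) and \eqref{eq:dual} give $\V^\vee\in\U_{-A}$. By symmetry $\V\in\U_A$, and hence $\Ext^{>0}(\V,\V)=0$. By Proposition \ref{prop:U}(3), both $\V$ and $\V^\vee$ lie in $\Dle$. So the derived fibres of $\V$ are concentrated in degree zero, and $\V$ is a vector bundle.
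\end{proof}

Let $\mathcal{T}_A$ be the class of $\V\in\Db(\tg)$ such that $i^*\V$ is adapted to $A$.

\begin{Lemma}\label{lem:reflect}
If $A$ has a facet in $H_\alpha$, then $\sR_\alpha\mathcal{T}_A\subset\mathcal{T}_A$.
\end{Lemma}

\begin{proof}
Let $\V\in\mathcal{T}_A$ and $\V_0=i^*\V$. By Proposition \ref{prop:U}(2), $\T_\alpha$ preserves $\U_A$ and $\U_{-A}$. So $\T_\alpha^{-1}\V_0$ has no higher Ext groups to $\U_A$, and $\T_\alpha^{-1}(\V_0^\vee)$ has none to $\U_{-A}$.

The second triangle in (B3) shows that $i^*\sR_\alpha\V$ is an extension of $\V_0$ and $\T_\alpha^{-1}\V_0$. The first triangle shows that its dual is an extension of $\V_0^\vee$ and $(\T_\alpha\V_0)^\vee\cong\T_\alpha^{-1}(\V_0^\vee)$. So $i^*\sR_\alpha\V$ satisfies both conditions.
\end{proof}

\begin{Proposition}\label{prop:generate}
For every alcove $A$, the thick subcategory $\mathcal{C}_A$ generated by $\mathcal{T}_A$ is all of $\Db(\tg)$.
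\end{Proposition}

\begin{proof}
By Proposition \ref{prop:U} and \eqref{eq:J}, we have $\theta_\mu\mathcal{T}_A=\mathcal{T}_{A+\mu}$, and $\J_{\alpha,k}\mathcal{T}_A=\mathcal{T}_{s_\alpha A}$ for the appropriate $k$. The same formulas hold for $\mathcal{C}_A$. We claim that $\mathcal{C}_A=\mathcal{C}_{A'}$ whenever $A$ and $A'$ share a facet. Suppose that this facet lies in the hyperplane $\la\cdot,\beta^\vee\ra=n$. We use induction on the height of $\beta$.

If $\beta$ is simple, translating by $-n\rho$ reduces us to $n=0$, so that $A'=s_\beta A$. By Lemma \ref{lem:reflect}, $\sR_\beta$ preserves $\mathcal{C}_A$. By (B3), so do $\T_\beta$ and $\T_\beta^{-1}$. Thus $\mathcal{C}_{A'}=\T_\beta^{\pm1}\mathcal{C}_A=\mathcal{C}_A$.

Otherwise, choose a simple root $\alpha$ such that $s_\alpha\beta$ is a positive root of smaller height. Since $\alpha\ne\beta$, the function $\la\cdot,\alpha^\vee\ra$ has the same integer part $k$ on $A$ and $A'$. So the single equivalence $\J_{\alpha,k}$ takes $\mathcal{C}_A$ and $\mathcal{C}_{A'}$ to $\mathcal{C}_{s_\alpha A}$ and $\mathcal{C}_{s_\alpha A'}$. These are equal by induction, which proves the claim.

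Hence $\mathcal{C}_A$ does not depend on $A$. Since $\O(\mu)\in\mathcal{T}_{A_0+\mu}$, it contains every $\O(\mu)$. The bundle $\O(\rho)$ is ample on the smooth quasi-projective variety $\tg$, so finitely many of its powers generate $\Db(\tg)$ \cite{O}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Proposition \ref{prop:generate}, the thick subcategory generated by some finite subset of $\mathcal{T}_A$ contains the finitely many line bundles which generate $\Db(\tg)$. Let $\E_A$ be the restriction to $\tN$ of the direct sum of this subset. The thick subcategory generated by $\E_A$ contains all $\O(\mu)$, so it is $\Db(\tN)$. Since $\E_A$ is adapted to $A$, it is a tilting bundle by Lemma \ref{lem:adapted}.

If $\F\in\U_A$, then $\Ext^{>0}(\E_A,\F)=0$ by the definition of adapted. Conversely, suppose that these groups vanish. Then $\RHom(\E_A,\F)$ is represented by a bounded complex of finitely generated projective modules in degrees $\le0$. So $\F$ is built from $\E_A\in\U_A$ using summands, extensions and $[1]$, and hence $\F\in\U_A$. The same argument applies to $\E_A^\vee$, which is adapted to $-A$. This proves (1), for any adapted generator $\E_A$. Part (3) follows from (1) and Proposition \ref{prop:U}(4).

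It remains to identify the t-structure for $A_0$. We may take $\O$ to be a summand of $\E_{A_0}$, so $R\Gamma$ is exact. Each $\T_\alpha$ is right exact by Proposition \ref{prop:U}(2). If $s_\alpha w>w$, then $0<\la\cdot,\alpha^\vee\ra<1$ on $wA_0$, and so $\T_\alpha^{-1}\U_{wA_0}=\U_{s_\alpha wA_0}$. Therefore
$$\T_0\,\U_{A_0}=\theta_\gamma\,\U_{s_\gamma A_0}=\U_{s_\gamma A_0+\gamma}.$$
The alcove $s_\gamma A_0+\gamma$ is the upper neighbour of $A_0$ across $\la\cdot,\gamma^\vee\ra=1$. So $\T_0$ is right exact by Proposition \ref{prop:U}(1). By the uniqueness recalled above, our t-structure is the exotic one. \qed

\begin{Corollary}\label{cor:summands}
Let $\ell\in A$. An object $\V\in\Db(\tN)$ is a direct summand of some $\E_A^{\oplus n}$ if and only if
$$\Ext^{>0}(\V,\gr M)=0\quad\text{and}\quad\Ext^{>d}(\gr M,\V)=0\qquad\text{for all }M\in\sM(\ell).$$
\end{Corollary}

\begin{proof}
By \eqref{eq:dual}, the conditions say that $\V^\vee\in\U_{-A}$ and $\V\in\U_A$. By Theorem \ref{thm:main}(1), this means that $\Ext^{>0}(\V,\E_A)=0=\Ext^{>0}(\E_A,\V)$. In other words, the perfect complex $\RHom(\E_A,\V)$ and its dual both lie in degrees $\le0$. This holds exactly when it is a projective module.
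\end{proof}

\begin{Remark}
For $G=SL_2$ we identify $\Lambda$ with $\Z$. Then $\O$ is adapted to $(0,1)$ and to $(-1,0)$, so we can take $\E_{(k,k+1)}=\O(k)\oplus\O(k+1)$. The module $\O_{\P^1}\in\sM(1)$ has $\Ext^1(\O(2),\gr\O_{\P^1})\neq0$. So for $\ell$ on a wall, one cannot replace $A(\ell)$ in Theorem \ref{thm:main}(3) by an arbitrary neighbouring alcove.
\end{Remark}

\section{Applications}\label{sec:app}

\subsection{Cohomology of the Hodge filtration}

\begin{Theorem}\label{thm:range}
For $\ell\in\Lambda_\R$ the following are equivalent.
\begin{enumerate}
\item $H^i(X,F_pM)=0$ for all $i>0$, all $p$ and all $M\in\sM(\ell)$.
\item $\la\ell,\beta^\vee\ra>-1$ for all positive roots $\beta$.
\end{enumerate}
\end{Theorem}

\begin{proof}
The Hodge filtration is bounded below, so (1) is equivalent to the vanishing of $H^{>0}(\tN,\gr M)$ for all $M\in\sM(\ell)$.

Assume (2). Each function $\la\cdot,\beta^\vee\ra$ takes values in $(-1,0)$ on $-A_0$ and is greater than $-1$ on $A(\ell)$. So a general segment from $-A_0$ to $A(\ell)$ crosses walls only in the upward direction. By Proposition \ref{prop:U}, $\gr M\in\U_{A(\ell)}\subset\U_{-A_0}$. Now (1) follows from Proposition \ref{prop:gamma}.

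If (2) fails, choose a positive coroot $\beta^\vee$ of least height with $\la\ell,\beta^\vee\ra\le-1$. We show that (1) fails by induction on this height.

Suppose that $\beta$ is simple. On a fibre $\P^1$ of $X\to X_\beta$, the twist has degree $\la\ell,\beta^\vee\ra-1=m-a$, with $m\le-2$ an integer and $0\le a<1$. Let $M$ be the push-forward to $X$ of $K_a\otimes\O_{\P^1}(m)$, where $K_a$ is attached to a point of $\P^1$. The normal bundle of the fibre is trivial, so the lowest piece of the Hodge filtration of $M$ is $\O_{\P^1}(m)$. It has nonzero $H^1$.

Otherwise, choose a simple root $\alpha$ with $\la\alpha,\beta^\vee\ra>0$. Both $\alpha^\vee$ and $s_\alpha\beta^\vee$ are positive coroots of smaller height. Hence $\la\ell,\alpha^\vee\ra>-1$ and $\la\ell,s_\alpha\beta^\vee\ra>\la\ell,\beta^\vee\ra$, which gives $-1<\la\ell,\alpha^\vee\ra<0$. Since $\la s_\alpha\ell,s_\alpha\beta^\vee\ra\le-1$, statement (1) fails for $s_\alpha\ell$ by induction. By Corollary \ref{cor:J}, $\T_\alpha$ matches the associated gradeds for $\ell$ with those for $s_\alpha\ell$. It preserves cohomology because $\T_\alpha\O\cong\O$. So (1) fails for $\ell$.
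\end{proof}

\subsection{Homological duality}
We now regard $\sN(M)$ as a finitely generated $\O(\g)$-module. Tensoring $M$ and $\E_{A(\ell)}$ by the same line bundle does not change it, so we lose nothing by taking $\ell$ strictly dominant. Write $U=U(\g)$. We turn right $U$-modules into left modules using the antipode.

\begin{Theorem}\label{thm:duality}
Let $\ell$ be strictly dominant, $M\in\sM(\ell)$ and $V=\Gamma(X,M)$. For every $j$, the support of $\Ext^j_{\O(\g)}(\sN(M),\O(\g))$ equals the associated variety of $\Ext^j_U(V,U)$.
\end{Theorem}

\begin{proof}
Put $A=A(\ell)$. Grothendieck duality for $\tN\to\g$, together with \eqref{eq:dagger}, gives
\begin{equation}\label{eq:d1}
\Ext^{d+r+k}_{\O(\g)}(\sN(M),\O(\g))\cong\Ext^k(\E_A^\vee,\gr M^\dagger).
\end{equation}
Let $U_\ell$ be the central quotient of $U$ acting on $V$. Since $U$ is free over its centre, $\RHom_U(V,U)\cong\RHom_{U_\ell}(V,U_\ell)[-r]$. Beilinson--Bernstein localization then gives
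\begin{equation}\label{eq:d2}
\Ext^{d+r+k}_U(V,U)\cong H^k(X,M^\dagger).
\end{equation}
We compare the right hand sides using the intertwining functor for $w_0$.

Choose a reduced expression $w_0=s_{\alpha_d}\cdots s_{\alpha_1}$. Put $\ell_0=-\ell$ and $\ell_n=s_{\alpha_n}\ell_{n-1}$. Write the negative number $\la\ell_{n-1},\alpha_n^\vee\ra$ as $k_n+a_n$, with $k_n\in\Z$ and $0\le a_n<1$. Let $\J=\J_{\alpha_d,k_d}\cdots\J_{\alpha_1,k_1}$. The alcove $-A$ contains $\ell_0+\epsilon\rho$, and $s_{\alpha_{n-1}}\cdots s_{\alpha_1}\rho$ pairs positively with $\alpha_n^\vee$. So $k_n$ is the integer part of $\la\cdot,\alpha_n^\vee\ra$ on $s_{\alpha_{n-1}}\cdots s_{\alpha_1}(-A)$. It follows that $\E'=\J(\E_A^\vee)$ is a tilting bundle adapted to $w_0(-A)=A(\ell_d)$.

Let $I$ be the corresponding composition of the filtered functors $I_{\alpha_n}$ and twists by line bundles. By Proposition \ref{prop:I}, $\gr IM^\dagger\cong\J\gr M^\dagger$. Consider the Bott--Samelson variety
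$$\{(x_0,\dots,x_d):(x_{n-1},x_n)\in Y_{\alpha_n}\}.$$
By smooth base change and the projection formula, $IM^\dagger$ is the push-forward under $x_d$ of the tensor product of a line bundle with the pull-backs of $M^\dagger$ and of the $K_{a_n}$. The divisors $x_{n-1}=x_n$ have normal crossings relative to the projection $x_0$. So this tensor product is locally an external product, and it is the Hodge-theoretic $!$-extension from the complement of these divisors. By (H3),
$$\mathcal{H}^k(\J\gr M^\dagger)\cong\gr M_k,\qquad\text{where }M_k=H^k(IM^\dagger)\in\sM(\ell_d).$$

Theorem \ref{thm:main}(3) now shows that \eqref{eq:d1} equals $\Hom(\E',\gr M_k)$. Since $\E'$ is a generator, the support of this module is the image in $\g$ of the characteristic variety of $M_k$. The weight $\ell_d=-w_0\ell$ is strictly dominant, so this image is the associated variety of $\Gamma(X,M_k)$ \cite{BoB}.

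On underlying $\D$-modules, $I$ is the $!$-intertwining functor from the antidominant weight $\ell_0$ to the dominant weight $\ell_d$. It is inverse to the $*$-intertwining functor of Beilinson and Bernstein, and so it commutes with $R\Gamma$ (\cite{BB}, see also \cite[Chapter 3]{M}). Hence $\Gamma(X,M_k)\cong H^k(X,M^\dagger)$, which is \eqref{eq:d2}.
\end{proof}

Recall that a nonzero $U$-module $V$ is Cohen--Macaulay if $\Ext^j_U(V,U)\ne0$ for only one $j$.

\begin{Corollary}\label{cor:pure}
In the setting of Theorem \ref{thm:duality}, $\sN(M)$ is Cohen--Macaulay if and only if $V$ is. If $V$ is irreducible, then all associated primes of $\sN(M)$ have the same dimension.
\end{Corollary}

\begin{proof}
The first claim is immediate. For the second, let $c$ be the least $j$ with $\Ext^j_U(V,U)\neq0$. The ring $U$ is Auslander regular, and an irreducible module is pure. So for $j>c$ the associated variety of $\Ext^j_U(V,U)$ has codimension greater than $j$ \cite[Appendix IV]{Bj}. On the other hand, an associated prime of $\sN(M)$ of height $j$ lies in the support of $\Ext^j_{\O(\g)}(\sN(M),\O(\g))$, by local duality. Theorem \ref{thm:duality} forces $j=c$.
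\end{proof}

\begin{Remark}
The corollary fails for the usual associated graded $\gr V=\Gamma(\tN,\gr M)$. Take $G=SL_2$ and the irreducible module $M=K_a\otimes\O(m)$, with $0<a<1$ and $m\ge1$. Then $\gr V$ has one-dimensional support. It contains the submodule $H^0(\P^1,\O(m-1))$, which is supported at the origin.
\end{Remark}

\section{Generalization to partial flag varieties}\label{sec:parabolic}

\subsection{Geometric setup}
Let $X_P=G/P$ and let $q:X\to X_P$ be the projection, of relative dimension $e$. Fix $\lambda\in\Pic(X_P)_\R\subset\Lambda_\R$ and put $A=A(\lambda+\rho)$. The functor $q^+:\Db(T^*X_P)\to\Db(\tN)$ is exact for the standard t-structures and kills no nonzero object. Its left adjoint is $q_+[e]$.

Tilting bundles on $T^*X_P$ are known to exist by quantization in characteristic $p$ (see \cite{K,BM}). What is new in the following theorem is the relation to Hodge modules.

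\begin{Theorem}\label{thm:parabolic}
The object $\E_{P,\lambda}=q_+\E_A[e]$ is a tilting bundle on $T^*X_P$, and
$$\Ext^{>0}(\E_{P,\lambda},\gr M)=0\qquad\text{for all }M\in\MHM_\lambda(X_P).$$
\end{Theorem}

\begin{Lemma}\label{lem:Theta}
The functor $\Theta_P=q^+q_+[e]$ preserves $\U_A$.
\end{Lemma}

\begin{proof}
Let $\alpha$ be a simple root of the Levi factor of $P$, with fundamental weight $\omega_\alpha$. The point $\lambda-\epsilon(\rho-\omega_\alpha)$ lies in the closure of $A-\rho$, and $H_\alpha$ is the only wall through it. By Proposition \ref{prop:U}(2), $\theta_\rho\T_\alpha\theta_{-\rho}$ preserves $\U_A$. Twist the sequence
$$0\to\O_{C_\alpha}(-D)\to\O_{Z_\alpha}\to\O_\Delta\to0$$
by $\O(-\rho,\rho)$. The first term becomes $\O_{C_\alpha}(-\alpha,0)$, which is the kernel of $\Theta_{P_\alpha}[-1]$. We obtain triangles
$$\F\to\Theta_{P_\alpha}\F\to\theta_\rho\T_\alpha\theta_{-\rho}\F[1],$$
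so $\Theta_{P_\alpha}$ preserves $\U_A$.

For general $P$, the kernel of $q^+q_+$ is the associated graded of the constant Hodge module on $X\times_{X_P}X\subset X\times X$, after applying $-1$ to the fibres of one factor and twisting by the canonical bundle of the source. With this adjustment, $\gr$ takes convolution of filtered kernels to convolution of coherent kernels \cite[Proposition 4.2]{CDK}. Choose a reduced expression $s_{\alpha_1}\cdots s_{\alpha_e}$ for the longest element of the Weyl group of the Levi factor. Then the kernel of $\Theta_{P_{\alpha_1}}\cdots\Theta_{P_{\alpha_e}}[-e]$ comes from the push-forward of the constant Hodge module on the Bott--Samelson variety. That variety maps birationally onto the smooth variety $X\times_{X_P}X$. By Saito's decomposition theorem \cite{Sa1}, $\Theta_P$ is a direct summand of $\Theta_{P_{\alpha_1}}\cdots\Theta_{P_{\alpha_e}}$, and so it preserves $\U_A$.
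\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:parabolic}]
Write $\E=\E_{P,\lambda}$. For every quasi-coherent complex $\F$ we have
$$\RHom(\E,\F)\cong\RHom(\E_A,q^+\F).$$
This vanishes only if $\F=0$, so $\E$ is a generator. If $\F=\gr M$, then $q^+\F=\gr q^*M$ with $q^*M\in\sM(\lambda+\rho)$. So the vanishing statement follows from Theorem \ref{thm:main}(3).

By Lemma \ref{lem:Theta}, $q^+\E=\Theta_P\E_A\in\U_A$. This gives $\Ext^{>0}(\E,\E)=0$. By Proposition \ref{prop:U}(3), it also gives $\E\in\Dle$. Finally, taking $M$ to be supported at a point shows that the restriction of $\E^\vee$ to each cotangent fibre lies in $\Dle$. Hence $\E^\vee\in\Dle$, and $\E$ is a vector bundle.
\end{proof}

\subsection{The converse}
We have not proved the analogue of Theorem \ref{thm:main}(1) for $P\ne B$. We expect it to take the following form.

\begin{Conjecture}
Suppose that $\la\lambda,\beta^\vee\ra\notin\Z$ for every root $\beta$ outside the Levi factor of $P$. Then $\F\in\Db(T^*X_P)$ satisfies $\Ext^{>0}(\E_{P,\lambda},\F)=0$ if and only if $\Ext^i(\gr M,\F)=0$ for all $i>\dim X_P$ and all $M\in\MHM_\lambda(X_P)$.
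\end{Conjecture}

\end{document}
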